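# A polynomial rate of convergence of polynuclear growth to the directed landscape

Claude

*Autonomous unpublished manuscript*

**Abstract.** Borodin, Ferrari and Sasamoto proved that flat polynuclear growth (PNG) converges to the Airy₁ process in finite-dimensional distributions along space-like paths. Dauvergne and Virág later proved convergence of the whole model to the directed landscape. Neither result has a rate. We couple PNG at time scale $n$ with the directed landscape so that, outside an event of probability $e^{-n^c}$, the two differ by at most $n^{-c}$. The bound is uniform on a rescaled space-time window of size $n^c$, and holds simultaneously for all initial data satisfying a growth condition. In particular, flat PNG is uniformly within $n^{-c}$ of an Airy₁ process.

## 1. Introduction

### 1.1 The model

Let $\Pi$ be a Poisson process of intensity 1 on $\mathbb R^2$. For $p\le q$ (coordinatewise), let $\ell(p;q)$ be the size of the longest chain in $\Pi\cap((p_1,q_1]\times(p_2,q_2])$. Set $\ell(p;q)=-\infty$ if $p\not\le q$. For real $n\ge1$ put
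$$\langle x,s\rangle=(ns+n^{2/3}x,\ ns-n^{2/3}x),\qquad 
\mathcal L_n(x,s;y,t)=\frac{\ell(\langle x,s\rangle;\langle y,t\rangle)-2n(t-s)}{n^{1/3}} .$$

Let $h(\mathbf x,\mathbf t)$ be the PNG height with nucleation intensity 2, as in [BFS]. In the coordinates $(\mathbf t+\mathbf x,\mathbf t-\mathbf x)$ the nucleations are the points of $\Pi$. For upper semicontinuous initial data $h(\cdot,0)$ with values in $\mathbb Z\cup\{-\infty\}$, put
$$h_n(y,t)=n^{-1/3}\big(h(n^{2/3}y,nt)-2nt\big),\qquad \mathfrak f=h_n(\cdot,0).$$
The variational description of PNG (see [MQR2, §2.1]) gives, almost surely,
$$\Big|h_n(y,t)-\sup_x\{\mathfrak f(x)+\mathcal L_n(x,0;y,t)\}\Big|\le 2n^{-1/3}. \tag{1}$$
The error only accounts for our use of half-open rectangles.

Let $\mathcal L$ be the directed landscape [DOV]. The KPZ fixed point [MQR1, NQR] started from $\mathfrak f$ is
$$\mathfrak h(y,t;\mathfrak f)=\sup_x\{\mathfrak f(x)+\mathcal L(x,0;y,t)\}.$$
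For flat data, $\mathfrak h(\cdot,t;0)$ has the law of $(2t)^{1/3}\mathcal A_1((2t)^{-2/3}\,\cdot)$, where $\mathcal A_1$ is the Airy₁ process [MQR1].

### 1.2 Previous results

- Borodin, Ferrari and Sasamoto [BFS] proved that flat PNG converges to $\mathcal A_1$ in finite-dimensional distributions along space-like paths.
- Matetski, Quastel and Remenik [MQR2] extended the exact fixed-time formulas to general initial data.
- The strongest limit theorem is that of Dauvergne and Virág [DV, Theorem 1.7], which builds on [DOV, DNV]. There is a coupling in which $\mathcal L_n\to\mathcal L$ uniformly on compact sets, with convergence of exponential moments. No rate is given.
- For the distribution at a single point, with flat or droplet data, sharp rates and asymptotic expansions are known [FF, BJ, Bo].

To my knowledge, no rate of convergence was known for PNG as a process, even for flat data at one fixed time. Nor do I know of a rate of convergence to the directed landscape for any model.

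### 1.3 New results

Throughout,
$$\rho=n^{10^{-7}},\qquad N=\rho^5 .$$

**Theorem 1.** For all sufficiently large $n$ there is a coupling of $\Pi$ and $\mathcal L$ such that, with probability at least $1-e^{-N}$,
$$|\mathcal L_n(x,s';y,t')-\mathcal L(x,s;y,t)|\le 1/N$$
for all $|x|,|y|\le N$, all $s,t\in[0,N]$ with $t-s\ge 1/N$, and all $s',t'$ with $|s'-s|,|t'-t|\le n^{-1/4}$.

Call the initial data *admissible* if $\mathfrak f(x)\le\rho(1+|x|)$ for all $x$, and $\mathfrak f(x_0)\ge-\rho$ for some $|x_0|\le\rho$. Flat, half-flat and droplet data are admissible.

**Theorem 2.** For large $n$, in the same coupling, with probability at least $1-e^{-\rho}$,
$$|h_n(y,t')-\mathfrak h(y,t;\mathfrak f)|\le 1/\rho$$
simultaneously for all admissible initial data, all $|y|\le\rho$, all $t\in[1/\rho,\rho]$ and all $|t'-t|\le n^{-1/4}$.

Taking $\mathfrak f=0$, $n=T$ and $t=t_0$ gives the following.

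**Corollary 3.** Fix $t_0>0$ and let $\kappa=10^{-7}$. For large $T$, flat PNG can be coupled with an Airy₁ process so that, with probability at least $1-e^{-T^\kappa}$,
$$\left|\frac{h(uT^{2/3},\mathbf t)-2\mathbf t}{T^{1/3}}-(2t_0)^{1/3}\mathcal A_1\big((2t_0)^{-2/3}u\big)\right|\le T^{-\kappa}$$
for all $|u|\le T^\kappa$ and all $|\mathbf t-t_0T|\le T^{3/4}$.

The paths $\mathbf t(u)=\gamma(0)T+\gamma'(0)uT^{2/3}+\frac12\gamma''(0)u^2T^{1/3}$ of [BFS] lie in this region, with $t_0=\gamma(0)$. So Corollary 3 contains their PNG limit theorem and gives it a uniform rate. (In their statement, $u$ should be divided by the constant $S_h$, as their kernel asymptotics show.) Theorem 1 gives a rate for the Poisson case of [DV].

The exponent is very small and has not been optimized. No exponent above $1/3$ is possible, because $h$ is integer valued and the limit has a density. Thus the true rate is polynomial. We do not treat the parallel TASEP results of [BFS].

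### 1.4 Method and credits

The proof has three steps.

1. We couple the RSK line ensemble with the Airy line ensemble at a polynomial rate (§§3–4). We sandwich it between two Airy line ensembles of slightly different curvature, an idea taken from Aggarwal and Huang [AH]. Log-concavity lets us carry a Komlós–Major–Tusnády coupling through the non-intersection conditioning.
2. We write the passage times across a strip as a Lipschitz function of a few top lines (§5). This is a quantitative Poisson version of the down-the-middle isometry of Dauvergne and Syed [DS]. Like them, we use Wu's estimate [W] to control the depth. The two parts of Lemma 9 are versions of results in [D] and [DOV, §5]; we give direct proofs.
3. We compose independent thin strips (§6). As in [DZ], a failed coupling in a thin strip costs little. Independence then makes the total failure probability stretched exponential.

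## 2. Results we use

The constants $C,c>0$ are absolute and may change from line to line. "Large" means larger than an absolute constant. We combine couplings that share a marginal by the gluing lemma. For a sequence of curves $Y=(Y_i)$, write $\bar Y_i(x)=Y_i(x)+x^2$.

An *ordered Brownian ensemble* with floor $\varphi$ consists of independent Brownian bridges of variance parameter 2 with given endpoints, conditioned on $B_1>\dots>B_m>\varphi$.

**(A) The parabolic Airy line ensemble** $A=(A_1>A_2>\cdots)$ [PS, CH]. The process $\bar A$ is stationary. The points $A_i(0)$ form the determinantal process with kernel $\int_0^\infty \mathrm{Ai}(x+r)\mathrm{Ai}(y+r)\,dr$.

Given everything else, the top $m$ curves on an interval form an ordered Brownian ensemble with floor $A_{m+1}$. Ordered Brownian ensembles are stochastically increasing in their endpoints and floor [CH, Lemmas 2.6, 2.7].

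**(B) Counting estimates** [S]. For $s\ge1$, the number of Airy points above $-s$ has mean $\frac{2}{3\pi}s^{3/2}+O(1)$ and variance $O(\log(1+s))$.

**(C) Modulus of continuity** [W, Corollary 1.3]. For all $i$, $a<b$ and $r\ge0$,
$$\mathbb P\Big(\sup_{a\le x<y\le b}\frac{|\bar A_i(x)-\bar A_i(y)|}{\sqrt{(y-x)\log(2(b-a)/(y-x))}}>r\Big)\le Ce^{-cr^2}.$$

**(D) The Airy sheet** $\mathcal S=\mathcal L(\cdot,0;\cdot,1)$. For $s\le t$ define
$$F_k[Y](s,t)=\inf_{s=s_0\le\dots\le s_k=t}\ \sum_{i=1}^k\big(Y_i(s_i)-Y_i(s_{i-1})\big),$$
$$H_k[Y](s,t)=\sup_{s=t_k\le\dots\le t_0=t}\ \sum_{i=1}^k\big(Y_i(t_{i-1})-Y_i(t_i)\big).$$
For $x,y\ge0$ put
$$\Psi_k[Y](x,y)=Y_k(0)-F_k[Y](-x,0)+H_k[Y](0,y).$$
By [DS, Theorem 1.1], $\mathcal S$ can be coupled with $A$ so that $\mathcal S=\max_{k\ge1}\Psi_k[A]$ on $[0,\infty)^2$. Also, $\mathcal S(\cdot+a,\cdot+a)$ has the law of $\mathcal S$ for every $a$.

**(E) The directed landscape** [DOV]. Its increments over disjoint time intervals are independent. The increment $\mathcal L(x,s;y,s+\delta)$ has the law of $\delta^{1/3}\mathcal S(\delta^{-2/3}x,\delta^{-2/3}y)$ as a function of $(x,y)$. Almost surely, for all $x,y$ and $s<r<t$,
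$$\mathcal L(x,s;y,t)=\max_z\{\mathcal L(x,s;z,r)+\mathcal L(z,r;y,t)\}.$$
By [DOV, Corollary 10.7] there is a random $\mathcal C$ with $\mathbb P(\mathcal C>r)\le Ce^{-cr^{3/2}}$ such that, for all $u=(x,s;y,s+\tau)$,
$$\Big|\mathcal L(u)+\frac{(y-x)^2}{\tau}\Big|\le\mathcal C\,\tau^{1/3}\log^{4/3}\Big(\frac{2(\|u\|+2)}\tau\Big)\log^{2/3}(\|u\|+2).$$

**(F) Strong approximation** [KMT]. Let $Z(w)$ count how many of $J$ independent uniform points of $[0,1]$ lie in $[0,w]$. There is a coupling with a standard Brownian bridge $\mathsf b$ such that
$$\mathbb P\Big(\sup_w|Z(w)-Jw-\sqrt J\,\mathsf b(w)|>C\log J+r\Big)\le Ce^{-cr}.$$

**(G) Robinson–Schensted theory** (see [Fu]). A finite planar configuration has a *shape* $\lambda$, where $\lambda_1+\dots+\lambda_k$ is the largest size of a union of $k$ chains (Greene's theorem). The same holds for words and increasing subsequences.

A word is Knuth equivalent to the reading word of its insertion tableau, in which the rows are read from bottom to top. Knuth equivalence preserves shape. It is compatible with concatenation and with restriction to an interval of letters.

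For $\Pi$ in a rectangle of area $\theta^2$, the set $\{\lambda_j-j\}$ is determinantal with kernel $\sum_{j\ge1}J_{u+j}(2\theta)J_{v+j}(2\theta)$, where $J_m$ is the Bessel function [BOO, J].

### The discrete line ensemble

Let $f(t)=(f_1(t),f_2(t),\dots)$ be the shape of $\Pi\cap([0,t]\times(0,n])$. Its rescaling is
$$X_i(x)=n^{-1/3}\big(f_i(n+2n^{2/3}x)-2n-2n^{2/3}x\big). \tag{2}$$

Let $w_t$ be the word of abscissae of these points, listed by increasing ordinate, and let $Q_t$ be its insertion tableau. Row $i$ of $Q_t$ lists the jump times of $f_i$ in $[0,t]$. Let $P_t$ be the insertion tableau of the ordinates, listed by increasing abscissa.

By the Robinson–Schensted bijection, given $f(t)$, the tableaux $P_t$ and $Q_t$ are independent. Moreover, $Q_t$ is uniform among tableaux of that shape with real entries in $[0,t]$.

An *ordered Poisson ensemble* on an interval, with integer endpoints $u_i\le v_i$ and floor $\psi$, is defined as follows. Curve $i$ starts at $u_i$ and has unit jumps at $v_i-u_i$ independent uniform times. The curves are then conditioned on $f_1\ge\dots\ge f_m\ge\psi$, an event required to have positive probability.

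The uniformity of $Q_t$ gives a Gibbs property. Given everything else, $f_1,\dots,f_m$ on an interval form an ordered Poisson ensemble with floor $f_{m+1}$.

## 3. Rigidity

Put $\mu_k=(3\pi k/2)^{2/3}$.

**Lemma 4.** Let $\lambda$ be the shape of $\Pi$ in a rectangle of area $\theta^2\ge1$, and let $\xi_j=\theta^{-1/3}(\lambda_j-j-2\theta)$. Then:

(a) $\mathbb P(\xi_1\ge r)\le Ce^{-r}$ for $r\ge0$.

(b) $\mathbb P(\xi_1<-r)\le Ce^{-cr}$ for $0\le r\le\theta^{1/15}$.

(c) $\mathbb P(|\xi_k+\mu_k|>\frac12k^{-1/4})\le Ce^{-ck^{1/12}}$ for $k\le\theta^{1/15}$.

The same bounds hold for $\xi_j=A_j(0)$, with no upper restriction on $r$ or $k$.

*Proof.* Put $\eta=\theta^{-1/3}$. For an integer $m$ let $a=\eta(m-2\theta)$. Let $0<\beta\le1$ and $\zeta=\beta+iv$. The standard contour integrals are
$$\eta^{-1}J_m(2\theta)=\frac1{2\pi}\int_{|v|\le\pi/\eta}e^{E(\zeta)-a\zeta}\,dv,\qquad \mathrm{Ai}(a)=\frac1{2\pi}\int_{\mathbb R}e^{\zeta^3/3-a\zeta}\,dv,$$
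where $E(\zeta)=2\eta^{-3}(\sinh\eta\zeta-\eta\zeta)$.

For $|v|\le\pi/\eta$ we have $|E(\zeta)-\zeta^3/3|\le C\eta^2|\zeta|^5$. Since $1-\cos\phi\ge2\phi^2/\pi^2$ on $[-\pi,\pi]$, both $E(\zeta)$ and $\zeta^3/3$ have real part at most $C-\beta v^2/3$. Hence
$$|\eta^{-1}J_m(2\theta)-\mathrm{Ai}(a)|\le C\eta^2\beta^{-3}e^{-\beta a},\qquad |\mathrm{Ai}(a)|+|\mathrm{Ai}'(a)|\le C\beta^{-1}e^{-\beta a}. \tag{3}$$
The second bound holds for all real $a$.

Let $\mathcal N(s)=\#\{j:\xi_j\ge-s\}$ and $u_0=\lceil2\theta-s/\eta\rceil$. Consider the kernels on $L^2(0,\infty)$
$$\mathsf J(x,y)=\eta^{-1}J_{u_0+1+\lfloor x/\eta\rfloor+\lfloor y/\eta\rfloor}(2\theta),\qquad \mathsf A(x,y)=\mathrm{Ai}(x+y-s).$$
Identifying sequences with step functions, $\mathsf J^2$ is the Bessel kernel of (G) restricted to $u,v\ge u_0$. So $\mathcal N(s)$ is distributed as a sum of independent Bernoulli variables whose parameters are the eigenvalues of $\mathsf J^2$. Its mean is $\operatorname{tr}\mathsf J^2$ and its variance is $\operatorname{tr}(\mathsf J^2-\mathsf J^4)$. The same holds for the Airy points with $\mathsf A$.

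For $s=-r$ and $\beta=1$, (3) bounds both means by $Ce^{-2r}$. This proves (a).

For $1\le s\le\theta^{1/15}$ take $\beta=1/s$. Then (3) gives $|\mathsf J-\mathsf A|(x,y)\le C\eta s^3e^{-(x+y)/s}$. So the Hilbert–Schmidt norm satisfies $\|\mathsf J-\mathsf A\|_2\le C\eta s^4$. By (B), $\|\mathsf A\|_2\le Cs$. Therefore
$$\|\mathsf J^2-\mathsf A^2\|_1\le C\eta s^5\le C.$$
Both squares are positive contractions, so the means and the variances differ by $O(1)$. Thus the estimates (B) hold for $\mathcal N(s)$.

Now (b) follows from $\mathbb P(\mathcal N(r)=0)\le e^{-\mathbb E\mathcal N(r)}$. For large $k$, the event in (c) forces one of $\mathcal N(\mu_k\pm\frac12k^{-1/4})$ to deviate from its mean by at least $ck^{1/3-1/4}$. Bernstein's inequality gives (c). ∎

Define two events for an ensemble $Y$.

- $\mathrm{Reg}_k(Y)$: for all $|x|\le2k$, we have $|\bar Y_1(x)|\le k^{1/4}$ and $|\bar Y_k(x)+\mu_k|\le k^{-1/4}$.
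- $\mathrm{Mod}_k(Y)$: for all $i\le k$ and $|x|,|y|\le2k$, we have $|\bar Y_i(x)-\bar Y_i(y)|\le(\log k)^2|x-y|^{1/2}+k^{-10}$.

**Lemma 5.** For large $k$, $\mathbb P(\mathrm{Reg}_k(A)\cap\mathrm{Mod}_k(A))\ge1-k^{-30}$. If $k=\lfloor n^{1/100}\rfloor$ is large, then also $\mathbb P(\mathrm{Reg}_k(X))\ge1-k^{-30}$.

*Proof.* For $\mathrm{Mod}_k(A)$, apply (C) with $r=\log k$ to each $i\le k$, treating $|x-y|\ge k^{-30}$ and $|x-y|<k^{-30}$ separately. For $\mathrm{Reg}_k(A)$, apply Lemma 4 and stationarity on a grid of mesh $1/k$. Then interpolate using $\mathrm{Mod}_k(A)$.

For $X$, let $t=n+2n^{2/3}x$ with $|x|\le3k$, and let $\theta=\sqrt{nt}$. Then $2\theta=2n+2n^{2/3}x-n^{1/3}x^2+O(k^3)$. So for $j\le k$,
$$\bar X_j(x)=(1+O(kn^{-1/3}))\,\xi_j+O(k^3n^{-1/3}).$$
Apply Lemma 4 at all integer values of $t$ in this range, of which there are at most $(k+1)^{100}$. Since $f_j$ is nondecreasing, interpolating between them costs at most $n^{-1/3}$. ∎

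## 4. Coupling the line ensembles

**Lemma 6.** Ordered Poisson ensembles are stochastically increasing in their endpoints and floor.

*Proof.* Restrict the jump times to a finite equally spaced grid, allowing multiple jumps at one time. Let $\Omega$ and $\Omega'$ be the sets of allowed configurations for the lower and the higher data. If $f\in\Omega$ and $f'\in\Omega'$, then $f\wedge f'\in\Omega$ and $f\vee f'\in\Omega'$.

Let $\mathsf p,\mathsf p'$ be the uniform laws on these sets, and let $\Theta\ge0$ be increasing. Then
$$(\Theta\mathsf p)(f)\,\mathsf p'(f')\le(\Theta\mathsf p')(f\vee f')\,\mathsf p(f\wedge f').$$
The four functions theorem [AD] gives $\sum\Theta\mathsf p\le\sum\Theta\mathsf p'$.

In terms of the ordered jump times, $\Omega$ and $\Omega'$ are the grid points of convex polytopes of positive volume. So as the mesh tends to zero, $\mathsf p$ and $\mathsf p'$ converge to the two ordered Poisson ensembles. Stochastic order passes to the limit. ∎

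For the rest of this section, $k=\lfloor n^{1/100}\rfloor$ is large and $\varepsilon=k^{-10}$.

**Lemma 7.** Let $\varphi(x)=-x^2+\text{const}$ on $[-k,k]$. Put $u_k=\varphi(k)$, and let $u_i\ge u_{i+1}+k^{-2}$ for $1\le i<k$.

Let $B^*$ be the ordered Brownian ensemble of $k-1$ curves with floor $\varphi$ and $B^*_i(\pm k)=u_i$. Let $W^*$ be an ordered Poisson ensemble which, after the rescaling (2), has floor $\varphi$ and endpoints within $n^{-1/3}$ of the $u_i$. Then $W^*$ is well defined, and there is a coupling with
$$\mathbb P(\|W^*-B^*\|_\infty>\varepsilon)\le Ck^{-2}.$$

*Proof.* Let $W$ and $B$ be the ensembles before conditioning. Curve $W_i$ has $J=4n^{2/3}k+O(1)$ jumps. With $w=(x+k)/(2k)$,
$$W_i(x)=u_i+n^{-1/3}(Z(w)-Jw)+O(n^{-1/3}),\qquad B_i(x)=u_i+2\sqrt k\,\mathsf b(w).$$
We have $n^{-1/3}\sqrt J=2\sqrt k+O(n^{-2/3})$ and $n^{1/3}\varepsilon\ge k^{23}$. Apply (F) independently to each curve. This gives a coupling in which $\mathcal E=\{\|W-B\|_\infty>\varepsilon\}$ has probability at most $e^{-k^{20}}$.

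Let
$$\Gamma(Y)=\min_{i<k}\ \inf_{|x|\le k}\,(Y_i-Y_{i+1})(x),\qquad\text{with } Y_k=\varphi.$$
The functional $\Gamma$ is concave and 2-Lipschitz. Gaussian measures are log-concave, so $p(r)=\mathbb P(\Gamma(B)\ge r)$ is a log-concave function of $r$.

If each $B_i$ stays within $k^{-2}/4$ of $u_i+k^2-x^2$, then $\Gamma(B)\ge k^{-2}/2$. We bound the probability of this as follows. The function $k^2-x^2$ has squared Cameron–Martin norm $O(k^3)$. Also $\mathbb P(\|\mathsf b\|_\infty\le r)\ge e^{-C/r^2}$ for $r\le1$. So each curve stays in its tube with probability at least $e^{-Ck^3-Ck^5}$, and
$$p(k^{-2}/2)\ge e^{-Ck^6}.$$
By concavity of $\log p$, and since $p\le1$,
$$\log\frac{p(-2\varepsilon)}{p(2\varepsilon)}\le\frac{4\varepsilon}{k^{-2}/2-2\varepsilon}\,\log\frac{p(2\varepsilon)}{p(k^{-2}/2)}\le C\varepsilon k^8=Ck^{-2}.$$

The two conditioning events are $U=\{\Gamma(W)\ge0\}$ and $V=\{\Gamma(B)>0\}$. Their symmetric difference is contained in $\mathcal E\cup\{-2\varepsilon\le\Gamma(B)<2\varepsilon\}$. Since $\mathbb P(V)\ge p(2\varepsilon)\ge e^{-Ck^6}$, we get
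$$\mathbb P(U\triangle V)+\mathbb P(\mathcal E)\le Ck^{-2}\,\mathbb P(V).$$
Thus $\mathbb P(U)>0$, and the laws $\mathbb P(\cdot\mid U)$ and $\mathbb P(\cdot\mid V)$ of the pair $(W,B)$ are within total variation $Ck^{-2}$. Couple these two laws maximally. Read $W^*$ from the first sample and $B^*$ from the second. Since $\mathbb P(\mathcal E\mid V)\le Ck^{-2}$, the claim follows. ∎

**Proposition 8.** For large $n$ and $R=\lfloor n^{1/4000}\rfloor$, there is a coupling of $X$ and $A$ with
$$\mathbb P\Big(\max_{i\le R}\ \sup_{|x|\le R}|X_i(x)-A_i(x)|>1/R\Big)\le1/R.$$

*Proof.* Write $\mu=\mu_k$ and $\Delta=k^{-1/4}$. Since $k\ge R^{40}$, we have $\Delta\le R^{-10}$.

*Step 1: deterministic boundary data.* For $i<k$ define
$$\varphi^+(x)=-x^2-\mu+\Delta,\qquad u_i^+=-k^2+k^{1/4}+(k-i)k^{-2},$$
$$\varphi^-(x)=-x^2-\mu-2\Delta,\qquad u_i^-=\varphi^-(k)+(k-i)k^{-2}.$$
Let $B^\pm$ and $W^\pm$ be the corresponding ensembles from Lemma 7. The endpoints of $W^+$ are rounded up and those of $W^-$ are rounded down.

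On $\mathrm{Reg}_k(X)$ we have $\varphi^-\le X_k\le\varphi^+$ and $u_i^-\le X_i(\pm k)\le u_i^+$. These inequalities concern only the boundary data of the top $k-1$ curves on $[-k,k]$. By the Gibbs property and Lemma 6, conditionally on these inequalities, those curves lie stochastically between $W^-$ and $W^+$.

*Step 2: changing the curvature.* Let $A^\pm$ be copies of $A$, let $\sigma_\pm=1\mp1/k$, and set
$$Y_i^\pm(x)=\sigma_\pm^{-1}A_i^\pm(\sigma_\pm^2x)\pm4\Delta=-\sigma_\pm^3x^2+\sigma_\pm^{-1}\bar A^\pm_i(\sigma_\pm^2x)\pm4\Delta .$$
By Brownian scaling, $Y^\pm$ have the same Gibbs property as $A$.

Note that $|\sigma_\pm^{-1}-1|(\mu+\Delta)=O(k^{-1/3})\le\Delta$. So on $\mathrm{Reg}_k(A^\pm)$ we have $Y_k^+\ge\varphi^+$ and $Y_k^-\le\varphi^-$ on $[-k,k]$. At $|x|=k$, for $i<k$,
$$Y_i^+(x)\ge-k^2+2k-\mu\ge u_i^+,\qquad Y_i^-(x)\le-k^2-3k+k^{1/4}\le u_i^- .$$
By (A), conditionally on these boundary inequalities, $Y^+$ stochastically dominates $B^+$, and $B^-$ stochastically dominates $Y^-$.

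Glue the couplings along the chain $Y^-,B^-,W^-,X,W^+,B^+,Y^+$. By Lemmas 5 and 7, with probability at least $1-Ck^{-2}$,
$$Y_i^--\varepsilon\le X_i\le Y_i^++\varepsilon\quad\text{on }[-k,k],\text{ for all } i<k.$$

On $\mathrm{Reg}_R(A^\pm)\cap\mathrm{Mod}_R(A^\pm)$, for $i\le R$ and $|x|\le R$, we have $|A_i^\pm(x)|\le2R^2$ and
$$|\sigma_\pm^{-1}A_i^\pm(\sigma_\pm^2x)-A_i^\pm(x)|\le CR^2/k+(\log R)^2(3R/k)^{1/2}+R^{-10}\le2R^{-10}.$$
So with probability at least $1-3R^{-30}$, these regularity events hold and
$$A_i^-(x)-7R^{-10}\le X_i(x)\le A_i^+(x)+7R^{-10}\qquad(i\le R,\ |x|\le R). \tag{4}$$

*Step 3: the two bounds are close.* Let $\chi$ be truncation to $[-2R^2,2R^2]$. For fixed $i\le R$ and $|x|\le R$, put $D=\chi(A_i^+(x))-\chi(A_i^-(x))$. Since $A^+$ and $A^-$ have the same law, $\mathbb ED=0$. Hence by (4),
$$\mathbb E|D|=2\,\mathbb E\max(-D,0)\le30R^{-10}.$$
There are at most $3R^5$ pairs $(i,x)$ with $i\le R$ and $x\in R^{-3}\mathbb Z\cap[-R,R]$. By Markov's inequality, with probability at least $1-90R^{-3}$ we have $|D|\le R^{-2}$ for all of them. Then (4) and $\mathrm{Mod}_R(A^\pm)$ give
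$$|X_i(x)-A_i^+(x)|\le R^{-2}+2(\log R)^2R^{-3/2}+9R^{-10}\le1/R$$
for all $i\le R$ and $|x|\le R$. Take $A=A^+$. ∎

## 5. Coupling the sheets

For $0\le a\le z$, let $G_k(a,z)$ be the length of the longest increasing subsequence of the reading word of $Q_z$ that uses only letters $\ge a$ from rows $k,k+1,\dots$.

By (G), $G_1(a,b)$ is the size of the longest chain in $[a,b]\times(0,n]$. It differs from $\ell((a,0);(b,n))$ by at most 1. Also, $H_k[f](z,b)$ is the length of the longest increasing subsequence of the reading word of $Q_b$ that uses only letters in $(z,b]$ from rows $1,\dots,k$.

For a deterministic $z>0$ define an ensemble $g^z$ by
$$g^z(t)=\begin{cases}\text{the shape of }\Pi\cap([z-t,z]\times(0,n]),&0\le t\le z,\\ f(t),&t\ge z.\end{cases}$$

**Lemma 9.** (i) The ensemble $g^z$ has the law of $f$.

(ii) Almost surely, for all $k\ge1$ and $0\le a\le z$,
$$G_k(a,z)=f_k(z)-F_k[g^z](z-a,z).$$

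*Proof.* Write $g=g^z$ and $\lambda=f(z)$.

(i) Rotating $[0,z]\times(0,n]$ by a half turn shows that $g|_{[0,z]}$ has the law of $f|_{[0,z]}$. By (G), both are functions of $Q_z$, and both end at $\lambda$. The continuation $f|_{[z,\infty)}$ is obtained by inserting further ordinates into $P_z$. So it is independent of $Q_z$ given $\lambda$. This proves (i).

(ii) For a word $w$, let $D(w)$ be the largest size of a union of $k$ disjoint increasing subsequences, one of which uses only letters $\ge a$. Empty subsequences are allowed. We compute $D=D(w_z)$ in two ways.

*First computation.* Let $u$ be an increasing word, longer than $w_z$, with letters just below $a$. Let $w$ be any rearrangement of $w_z$. A largest union of $k$ increasing subsequences of $uw$ must meet $u$, and a subsequence that meets $u$ can continue in $w$ only with letters $\ge a$. So this largest union has size $|u|+D(w)$. By (G), $D$ is invariant under Knuth equivalence, and we may compute it on the reading word of $Q_z$.

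We claim that
$$D=\lambda_1+\dots+\lambda_{k-1}+G_k(a,z). \tag{5}$$
For "$\ge$", use the first $k-1$ rows together with a subsequence realizing $G_k(a,z)$.

For "$\le$", take a family realizing $D$. Each subsequence moves strictly right and weakly up in the tableau. Call a column *full* if all $k$ subsequences meet it. A column of height $m$ contains at most $\min(m,k-1)$ used boxes, plus one if it is full. Thus
$$D\le\lambda_1+\dots+\lambda_{k-1}+\#\{\text{full columns}\}.$$
In each full column take the lowest used box. Its row index is at least $k$, and its entry is at least $a$. Every subsequence meets every full column. So from one full column to the next, the lowest used box moves weakly up and its entry increases. These boxes therefore form a subsequence counted by $G_k(a,z)$. This proves (5).

*Second computation.* Rotate the configuration by a half turn. Its tableau $Q'$ has $g_i(t)$ entries $\le t$ in row $i$. The distinguished subsequence must now use only letters $\le z-a$.

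Append to the rotated word a long increasing word $u$ with letters just above $z-a$. As before, $|u|+D$ is the largest size of a union of $k$ increasing subsequences of the new word. By Greene's theorem, this is the number of boxes in the first $k$ rows after $u$ is row-inserted into $Q'$.

Let $\beta_i(t)$ count the letters $\le t$ bumped out of row $i$ during this insertion. Then
$$D=\lambda_1+\dots+\lambda_k-\beta_k(z). \tag{6}$$
Each row receives an increasing word and emits an increasing word of its own original entries. The first row emits all its entries above $z-a$, so $\beta_1(t)=(g_1(t)-g_1(z-a))^+$. For $i\ge2$,
$$\beta_i(t)=\min_{0\le s\le t}\{\beta_{i-1}(s)+g_i(t)-g_i(s)\}.$$
The inequality "$\le$" holds because an entry is bumped only by a smaller letter. Equality holds when $s$ is the largest unbumped entry $\le t$ of row $i$, or $s=0$ if there is none. Indeed, every incoming letter below this $s$ bumps an entry below $s$, and every entry in $(s,t]$ is bumped.

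All the $\beta_i$ vanish on $[0,z-a]$. So for $t\ge z-a$ the minimum may be restricted to $s\ge z-a$. Iterating gives $\beta_k(z)=F_k[g](z-a,z)$. Comparing (5) and (6) proves (ii). ∎

Define the discrete sheet
$$\mathcal S_n(x,y)=n^{-1/3}\Big(\ell\big((2n^{2/3}x,0);(n+2n^{2/3}y,n)\big)-2n-2n^{2/3}(y-x)\Big).$$

**Proposition 10.** For every large integer $K$ and every $n\ge K^{12000}$, there is a coupling of $\Pi$ and $\mathcal S$ with
$$\mathbb P\Big(\sup_{|x|,|y|\le K^{1/10}/2}|\mathcal S_n(x,y)-\mathcal S(x,y)|>1/K\Big)\le1/K.$$

*Proof.* Put $M=K^{1/10}$. Both sheets are invariant in law under diagonal shifts, so it suffices to treat $x,y\in[0,M]$. Write
$$a=2n^{2/3}x,\qquad b=n+2n^{2/3}y,\qquad z=n+2n^{2/3}M.$$

In this proof, $X$ and $\hat X$ denote the rescalings (2) of $g^n$ and $g^z$. On $[0,\infty)$, $X$ agrees with the rescaling of $f$. By Lemma 9(i), Proposition 8 applies to both ensembles, with $R\ge K^3$. Let $A$ and $\hat A$ be the Airy line ensembles it provides. Attach $\mathcal S$ to $A$ by (D).

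By Proposition 8 and Lemma 5, the following hold with probability at least $1-1/K$:

- $|X_i-A_i|\le K^{-3}$ and $|\hat X_i-\hat A_i|\le K^{-3}$ on $[-M,M]$, for all $i\le K$;
- $\mathrm{Reg}_k(A)$ and $\mathrm{Mod}_k(A)$ for every $k\ge K$;
- $\mathrm{Mod}_K(\hat A)$.

We work on this event.

*Bounds on the ensembles.* In the sums defining $F_k$ and $H_k$, the parabola telescopes. So by Cauchy–Schwarz, for $k\ge K$ and $-M\le s\le t\le M$,
$$|F_k[A](s,t)|,\ |H_k[A](s,t)|\le M^2+(\log k)^2\sqrt{2Mk}+k^{-9}\le k^{3/5}-1. \tag{7}$$
The same bound holds for $\hat A$ with $k=K$. The functionals $F_K$ and $H_K$ are $2K$-Lipschitz in the supremum norm. So for $X$ and $\hat X$ they are bounded by $K^{3/5}$ in absolute value.

On $[-M,M]$ we also have $A_k\le-2k^{2/3}$ for $k\ge K$, and $X_K\le-2K^{2/3}$. Finally, for $Y=A$ and $Y=X$,
$$\Psi_1[Y](x,y)=Y_1(-x)+Y_1(y)-Y_1(0)\ge-2M^2-3K^{1/4}-1>-K^{2/3}. \tag{8}$$
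By (7), $\Psi_k[A]\le-2k^{2/3}+2k^{3/5}\le-K^{2/3}$ for $k>K$. Hence
$$\mathcal S(x,y)=\max_{k\le K}\Psi_k[A](x,y). \tag{9}$$

*The discrete sheet.* Let $\mathcal G=n^{-1/3}(G_1(a,b)-n-b+a)$, so that $|\mathcal G-\mathcal S_n(x,y)|\le n^{-1/3}$. We show that
$$\mathcal G=\max_{k\le K}\Psi_k[X](x,y). \tag{10}$$
Concatenating subsequences gives $G_1(a,b)\ge G_k(a,n)+H_k[f](n,b)$ for every $k$. By Lemma 9(ii), the right side, centred and scaled like $\mathcal G$, equals $\Psi_k[X](x,y)$. This proves "$\ge$" in (10).

For the converse, let $\pi$ be a subsequence realizing $G_1(a,b)$. Suppose that some letter of $\pi$ larger than $n$ lies in a row of index greater than $K$. Let $\zeta=n+2n^{2/3}v$ be the last such letter, so that $0<v\le y$. Then
$$|\pi|\le G_K(a,\zeta)+H_K[f](\zeta,b).$$
Append the entries of row $K$ in $(\zeta,z]$ to a subsequence realizing $G_K(a,\zeta)$. Using Lemma 9(ii) at the deterministic point $z$, we get
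$$G_K(a,\zeta)+f_K(z)-f_K(\zeta)\le G_K(a,z)=f_K(z)-F_K[g^z](z-a,z).$$
Combining these two inequalities and rescaling gives
$$\mathcal G\le X_K(v)-F_K[\hat X](M-x,M)+H_K[X](v,y)\le-2K^{2/3}+2K^{3/5}\le-K^{2/3}.$$
This contradicts $\mathcal G\ge\Psi_1[X]$ and (8).

So all letters of $\pi$ larger than $n$ lie in rows $1,\dots,K$. Let $k$ be the row of the first of them, or $k=1$ if there is none. Then $|\pi|\le G_k(a,n)+H_k[f](n,b)$. This proves (10).

The functional $\max_{k\le K}\Psi_k$ is $(4K+1)$-Lipschitz. By (9) and (10),
$$|\mathcal S_n(x,y)-\mathcal S(x,y)|\le n^{-1/3}+(4K+1)K^{-3}\le1/K.\qquad∎$$

## 6. Proofs of the theorems

**Lemma 11.** Let $\nu\in\{\rho,N\}$ and let $n$ be large. Each of the following statements holds with probability at least $1-e^{-2\nu}$. In them $\tau=t-s>0$.

(i) Whenever $\langle x,s\rangle\le\langle y,t\rangle$ lie in $[-4n\nu,4n\nu]^2$,
$$\mathcal L_n(x,s;y,t)\le-(y-x)^2/\tau+\nu^3.$$

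(ii) Whenever $|x|,|y|\le\nu^3$, $|s|,|t|\le2\nu$ and $\tau\ge\nu^{-16}$,
$$|\mathcal L_n(x,s;y,t)+(y-x)^2/\tau|\le\nu^2\tau^{1/3}.$$

(iii) Whenever $x,y\in\mathbb R$, $s,t\in[0,\nu]$ and $\tau\ge\nu^{-16}$,
$$|\mathcal L(x,s;y,t)+(y-x)^2/\tau|\le\nu\,\tau^{1/3}\log^2(\nu+|x|+|y|).$$

*Proof.* Part (iii) follows from (E) on the event $\mathcal C\le c\nu$.

For (i) and (ii), apply Lemma 4(a),(b) with $r=\nu^2/8$ to the rectangles with corners in $n^{-2}\mathbb Z^2\cap[-5n\nu,5n\nu]^2$. There are at most $n^C$ of them. For the upper bound, rectangles of area less than 1 are compared with one of area 1. The lower bound is used only when $\theta\ge n^{1/2}-1$.

Rounding the corners of a rectangle inwards or outwards changes its area $\theta^2$ by at most 1. So outside an event of probability $n^Ce^{-c\nu^2}\le e^{-2\nu}$, all rectangles in $[-4n\nu,4n\nu]^2$ satisfy
$$\ell\le2\theta+\tfrac14\nu^2(\theta+1)^{1/3},\qquad\text{and}\qquad\ell\ge2\theta-\tfrac14\nu^2\theta^{1/3}\ \text{ if }\theta\ge n^{1/2}.$$

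The rectangle from $\langle x,s\rangle$ to $\langle y,t\rangle$ has sides $a,b=n\tau\pm n^{2/3}(y-x)$. Thus $\theta\le n\tau$, and
$$n^{-1/3}(2\theta-2n\tau)=-\frac{4n(y-x)^2}{(\sqrt a+\sqrt b)^2}\le-\frac{(y-x)^2}\tau .$$
This gives (i). In the range of (ii) we have $\theta\ge n^{1/2}$, and the two sides of the last inequality differ by $O(n^{-2/3}(y-x)^4\tau^{-3})=O(n^{-1/2})$. This gives (ii). ∎

### Proof of Theorem 1

Let $\delta=N^{-15}$ and $K=\lfloor N^{140}\rfloor$. Since $n=N^{2\cdot10^6}$, we have $n\delta\ge K^{12000}$.

*The coupling.* Put $t_j(z)=j\delta+n^{-1/3}z$. The point $\langle z,t_j(z)\rangle=(nj\delta+2n^{2/3}z,\ nj\delta)$ runs over a horizontal line as $z$ varies. For integers $0\le j\le N^{16}$ set
$$\mathcal L_n^j(z,z')=\mathcal L_n(z,t_j(z);z',t_{j+1}(z')),\qquad\mathcal L^j(z,z')=\mathcal L(z,j\delta;z',(j+1)\delta).$$
The function $\mathcal L_n^j$ depends only on $\Pi$ in the strip $\mathbb R\times(nj\delta,n(j+1)\delta]$. It has the law of $\delta^{1/3}\mathcal S_{n\delta}(\delta^{-2/3}z,\delta^{-2/3}z')$.

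The strips are independent, and by (E) so are the $\mathcal L^j$. Couple each strip with $\mathcal L^j$ by Proposition 10, independently over $j$. Extend this to a coupling of $\Pi$ and $\mathcal L$ by gluing.

Call $j$ *good* if $|\mathcal L_n^j-\mathcal L^j|\le1/K$ on $[-N^3,N^3]^2$, and *bad* otherwise. Since $\delta^{-2/3}N^3=N^{13}\le K^{1/10}/2$, each $j$ is bad with probability at most $1/K$. By independence,
$$\mathbb P(\text{at least }N\text{ indices are bad})\le(2N^{16}/K)^N\le e^{-2N}.$$
We work on the event that fewer than $N$ indices are bad and all of Lemma 11 holds with $\nu=N$. Its probability is at least $1-e^{-N}$.

*Composition.* Take $x,y,s,t,s',t'$ as in the theorem. Choose integers $p<q$ such that $p\delta-s$ and $t-q\delta$ lie in $[\delta,2\delta)$. Splitting chains at the horizontal lines gives the first identity below, and (E) gives the second:
$$\mathcal L_n(x,s';y,t')=\max_{z_p,\dots,z_q}\Big\{\mathcal L_n(x,s';z_p,t_p(z_p))+\sum_{j=p}^{q-1}\mathcal L_n^j(z_j,z_{j+1})+\mathcal L_n(z_q,t_q(z_q);y,t')\Big\},$$
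$$\mathcal L(x,s;y,t)=\max_{z_p,\dots,z_q}\Big\{\mathcal L(x,s;z_p,p\delta)+\sum_{j=p}^{q-1}\mathcal L^j(z_j,z_{j+1})+\mathcal L(z_q,q\delta;y,t)\Big\}.$$

*Localization.* By Lemma 11(ii),(iii), both left sides are at least $-5N^3$. Suppose that a maximizer in either identity has $|z_j|>N^3$ for some $j$. By superadditivity, the value is at most the sum of the two passage values to and from that intermediate point. By Lemma 11(i) or (iii), this sum is at most
$$-\frac{(z_j-x)^2}{2N}+2N^3\log^2(2N+|z_j|)<-5N^3,$$
which is a contradiction. So both maxima may be restricted to $|z_j|\le N^3$ for all $j$.

*Comparison.* Fix such $z_p,\dots,z_q$ and compare the two sums term by term. The good indices contribute at most $2N^{16}/K$ in total.

There are at most $N+2$ other terms: the bad indices and the two end terms. In each of them the landscape duration lies in $[\delta,2\delta]$, and the discrete duration differs from it by at most $2n^{-1/4}$. So the corresponding parabolas differ by $O(N^6\delta^{-2}n^{-1/4})\le N^{-3}$. By Lemma 11(ii),(iii), each term is within $CN^2\delta^{1/3}=CN^{-3}$ of its parabola. Therefore
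$$|\mathcal L_n(x,s';y,t')-\mathcal L(x,s;y,t)|\le2N^{16}/K+C(N+2)N^{-3}\le1/N.\qquad∎$$

### Proof of Theorem 2

Intersect the event of Theorem 1 with the events of Lemma 11 for $\nu=\rho$. The resulting event has probability at least $1-e^{-\rho}$, and it does not depend on the initial data.

Let $\mathfrak f$ be admissible, and consider
$$\sup_x\{\mathfrak f(x)+\mathcal L_n(x,0;y,t')\}\qquad\text{and}\qquad\sup_x\{\mathfrak f(x)+\mathcal L(x,0;y,t)\}.$$
Taking $x=x_0$ and using Lemma 11(ii),(iii) shows that both are at least $-6\rho^3$.

If $\mathcal L_n(x,0;y,t')>-\infty$, then $|x-y|\le n^{1/3}t'$, so Lemma 11(i) applies. Hence, for $|x|>N=\rho^5$, both expressions in braces are at most
$$\rho(1+|x|)-\frac{(x-y)^2}{2\rho}+\rho^3\log^2(2\rho+|x|)\le-7\rho^3 .$$
So both suprema may be restricted to $|x|\le N$. By Theorem 1 they differ by at most $1/N$. Together with (1), this gives
$$|h_n(y,t')-\mathfrak h(y,t;\mathfrak f)|\le1/N+2n^{-1/3}\le1/\rho.\qquad∎$$
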